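\documentclass[11pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\af}{\mathfrak{a}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\nn}[1]{|\!|\!| #1 |\!|\!|}
\numberwithin{equation}{section}

\begin{document}

\title{Homogenization of water waves over a rough bathymetry of large amplitude}
\author{Claude}
\date{Autonomous unpublished manuscript}

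\begin{abstract}
We study the full nonlinear water waves equations over a bottom of fixed height that oscillates on a scale much shorter than the depth. The bottom is a bounded stationary ergodic field, possibly discontinuous, and the waves are not small. We prove that the solutions converge almost surely, in every Sobolev norm and as long as the limit is regular, to those of an effective water waves system. The effective bottom is never the mean one. In two dimensions it is the line through the crests. In three dimensions it is a porous layer governed by the percolation of the level sets of the bottom: over a Gaussian seabed, the waves feel exactly the part of the relief that lies above its median. Then, we justify an anisotropic Saint-Venant system in the shallow water limit. For periodic bottoms the two limits can be taken together under a logarithmic condition.
\end{abstract}

\maketitle

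\section{Introduction}

\subsection{Presentation of the problem}

A seabed covered with ripples, rocks or artificial ridges varies on a scale much shorter than the waves that travel over it, and often by a sizeable fraction of the depth. A computation of the wave field cannot resolve such a bathymetry, and it has to be replaced by an effective one. This paper determines the effective bathymetry for the full irrotational water waves equations and proves that the replacement is legitimate.

\medskip

We take as vertical unit the depth $H_0$ above the crests of the bottom. If $L$ is the length of the waves and $L_{bott}$ the horizontal scale of the bottom, the two parameters are the shallowness $\mu=H_0^2/L^2\le1$ and the roughness scale $\gamma=L_{bott}/H_0$. The amplitudes of the waves and of the bottom are both of order one. The fluid occupies
\[
\Omega_\zeta=\Big\{(x,z)\in\R^d\times\R:\ b\Big(\frac{x}{\gamma\sqrt\mu}\Big)<z<\zeta(t,x)\Big\},\qquad -H\le b\le-1,\quad d=1,2.
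\]
In the formulation of Zakharov and Craig--Sulem \cite{Za,CS,La13}, the surface $\zeta$ and the surface potential $\psi$ solve
\begin{equation}\label{ww}
\left\{\begin{aligned}
&\partial_t\zeta=\G[\zeta]\psi,\\
&\partial_t\psi=-\zeta-\frac12|\nabla\psi|^2+\frac\mu2\,\frac{(\G[\zeta]\psi+\nabla\zeta\cdot\nabla\psi)^2}{1+\mu|\nabla\zeta|^2},
\end{aligned}\right.
\end{equation}
where the Dirichlet--Neumann operator is the symmetric operator defined by
\begin{equation}\label{dn}
(\G[\zeta]\psi,\psi)=\min\Big\{\int_{\Omega_\zeta}|\nabla\Phi|^2+\frac1\mu|\partial_z\Phi|^2:\ \Phi\in H^1(\Omega_\zeta),\ \Phi_{|z=\zeta}=\psi\Big\}.
\end{equation}
We are interested in the limit $\gamma\to0$.

\medskip

Bouharguane and Melinand \cite[Example 4]{BM} simulated a deep water model over a sinusoidal bottom of fixed height and decreasing period. Their solutions seemed to approach those over a flat bottom at the mean level, and they noted that homogenization at large amplitude had not been studied. Most of the literature concerns long waves. Rosales and Papanicolaou \cite{RP} derived effective equations formally, and their work was extended in \cite{CGNS,dB}. Formal homogenized models for bottoms made of ridges or plates are given in \cite{MM,PMC}. Craig, Lannes and Sulem \cite{CLS} proved the consistency of a shallow water model for periodic bottoms of small amplitude $\sqrt\mu$, with $\gamma=1$. Gloria and Lee \cite{GL} extended this to non-periodic bottoms. They stress that consistency has not been turned into convergence, because the estimates that are uniform in $\mu$ \cite{ASL,La13} involve smooth norms of the bottom. Paulsen \cite{Pa} proved convergence for linear waves over a step. On the elliptic side, Neumann problems with a periodic boundary of fixed amplitude go back to Brizzi and Chalot \cite{BC} and to Nevard and Keller \cite{NK}; see also \cite{AP} for thin domains. We know of no convergence result for the nonlinear equations \eqref{ww} over a rapidly varying bottom of large amplitude.

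\medskip

Our main result, Theorem \ref{main}, gives this convergence for every stationary ergodic bottom and every fixed $\mu$. The limit is the \emph{effective system}: it is \eqref{ww} with $\G[\zeta]\psi=(\mu^{-1}\partial_z\Phi-\nabla\zeta\cdot\nabla\Phi)_{|z=\zeta}$, where
\begin{equation}\label{eff}
\mu\Delta\Phi+\partial_z^2\Phi=0\ \text{ for }-1<z<\zeta,\qquad \Phi_{|z=\zeta}=\psi,\qquad \partial_z\Phi=m(\sqrt\mu D)\Phi\ \text{ at }z=-1 .
\end{equation}
The symbol $m\geq 0$ is deterministic and is given by the cell problem \eqref{defm}. The convergence is almost sure, in all Sobolev norms, on any time interval where the limit is smooth, stays above the crests and satisfies the Rayleigh--Taylor condition.

Theorem \ref{structure} identifies $m$. If $d=1$ then $m=0$, so the waves see a flat bottom at the level of the \emph{crests}. If $d=2$, the water can flow around the crests. Let $\theta(z)$ be the probability that a given point lies in an unbounded component of $\{b<z\}$, and let $A(z)$ be the effective conductivity of this set. When there is at most one unbounded component at each level,
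\begin{equation}\label{formula}
m(k)=\inf\Big\{\int_{-H}^{-1}\big(\theta(z)\,\varphi'(z)^2+(k\cdot A(z)k)\,\varphi(z)^2\big)dz:\ \varphi\in H^1(-H,-1),\ \varphi(-1)=1\Big\}.
\end{equation}
So the bottom acts as a porous layer, with vertical permeability $\theta$ and horizontal permeability $A$, that extends from the crests down to the percolation threshold. Unless $m=0$, no flat bottom is equivalent to this layer. In particular, for the full equations the mean level is never the right one when $b$ is not constant.

Finally, Theorem \ref{shallow} justifies, for waves of order one, the Saint-Venant system
\begin{equation}\label{sv}
\left\{\begin{aligned}
&\partial_t\zeta+\nabla\cdot\big((1+\zeta)\nabla\psi+A_*\nabla\psi\big)=0,\\
&\partial_t\psi+\zeta+\tfrac12|\nabla\psi|^2=0,
\end{aligned}\right.
\qquad A_*=\int_{-H}^{-1}A(z)\,dz .
\end{equation}
For ergodic bottoms we let $\gamma\to0$ first and then $\mu\to0$. For periodic bottoms it is enough that $\mu\to0$ and $\gamma|\log\mu|\to0$. We do not treat the regime $\gamma=1$ of \cite{CLS,GL}, and we give a rate in $\gamma$ only for $d=1$.

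\medskip

Three tools come from earlier work. That a submerged bottom acts on the surface as a smoothing operator, whatever its regularity, is an observation of Alazard, Burq and Zuily \cite{ABZ}. The linearization of \eqref{ww}, the norms adapted to small $\mu$ and the use of a Nash--Moser scheme are due to Lannes \cite{La05} and Alvarez-Samaniego and Lannes \cite{ASL}. The elliptic limit uses stochastic two-scale convergence in the form of Zhikov and Pyatnitskii \cite{ZP}. Here the domain has no regularity and no uniform connectedness, so there are no extension operators, and we rely on a duality lemma instead.

\medskip

In Section \ref{s2} we prove a stability theorem that is uniform in $\mu$ and over a class of nonlocal bottom conditions. In Section \ref{s3} we homogenize the bottom and compute $m$. Section \ref{s4} contains the convergence theorems. Section \ref{s5} treats three examples: two-dimensional waves, parallel ridges and a Gaussian seabed.

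\subsection{Notations and assumptions}

\begin{itemize}
\item $\nabla$, $\Delta$, $\partial^\alpha$ and $D=-i\nabla$ act on the horizontal variable $x$, and $\jb\xi=(1+|\xi|^2)^{1/2}$. The Fourier transform is unitary.
\item $|\cdot|_n$ is the norm of $H^n(\R^d)$, $(\cdot,\cdot)$ is the $L^2$ pairing and $H^\infty=\bigcap_nH^n$. We write $\|\cdot\|_{j,n}$ for the norm of $C^j([0,T];H^n)$. A function of $(t,x)$ is called \emph{smooth} if it belongs to $C^2([0,T];H^\infty)$.
\item We set $\p(\xi)=\jb\xi(1+\sqrt\mu\jb\xi)^{-1/2}$, $|f|_{X^n}=|\p(D)f|_n$ and $X=X^0$. Uniformly for $0<\mu\le1$, we have $\jb\xi^{1/2}/\sqrt2\le\p(\xi)\le\jb\xi$ and $\p(\xi)\le C\jb{\xi-\eta}\p(\eta)$. Hence $|vf|_X\le C|v|_3|f|_X$.
\item $(\Omega,\PP)$ is a complete standard probability space with a measurable, measure preserving, ergodic action $(\tau_y)_{y\in\R^d}$. A random variable $v$ is identified with its realization $y\mapsto v(\tau_y\omega)$. The $\mathbb Z^d$-periodic case is $\Omega=\R^d/\mathbb Z^d$; there, ``almost surely'' can be replaced by ``for every $\omega$'' in all the results.
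\item The bottom $b$ is a random variable with values in $[-H,-1]$ whose realizations are upper semicontinuous. We assume $\PP(b>z)>0$ for all $z<-1$, which only says that $-1$ is the level of the crests.
\item $h\in(0,1)$ is the depth of an auxiliary plane lying between the crests and the surface, and $\delta=1-h$.
\end{itemize}

\section{The water waves equations with a bottom operator}\label{s2}

In this part, everything that lies below the plane $z=-h$ is replaced by an operator on that plane.

\begin{defi}\label{bottomop}
A \emph{bottom operator} with constants $(K_n)_{n\ge0}$ is a real, symmetric, nonnegative operator $\Lambda=\lambda(D)+S$, where $\lambda$ is a real even $C^1$ function and
\[
\lambda(0)=0,\qquad|\nabla\lambda(\xi)|\le\frac{K_0|\xi|}{1+\sqrt\mu|\xi|},\qquad |Sf|_n\le K_n|f|_{-n}\quad(n\ge1).
\]
\end{defi}

Note that $|\lambda|\le K_0\p^2$. For $\zeta>-h$, we define $\G=\G[\zeta]$ by
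\begin{equation}\label{dnL}
(\G\psi,\psi)=\min_{\Phi_{|z=\zeta}=\psi}\ \int_{-h<z<\zeta}\Big(|\nabla\Phi|^2+\frac1\mu|\partial_z\Phi|^2\Big)+(\Lambda\Phi_{|z=-h},\Phi_{|z=-h}).
\end{equation}
We write \eqref{ww} as $\partial_tU=F(U)$ with $U=(\zeta,\psi)$, and we set
\[
B=\frac{\G\psi+\nabla\zeta\cdot\nabla\psi}{1+\mu|\nabla\zeta|^2},\qquad V=\nabla\psi-\mu B\nabla\zeta,\qquad a=1+\mu(\partial_t+V\cdot\nabla)B .
\]
At the surface, $\nabla\Phi=V$ and $\partial_z\Phi=\mu B$. The Rayleigh--Taylor condition is $\inf a>0$. In this section the constants depend on $h$, on $(K_n)$, on the order of the estimate and on the bounds $c_0$, $M$ in the statements. They do not depend on $\mu$, nor on $\Lambda$ in any other way.

\begin{lemma}\label{ell}
Let $\zeta,\psi\in H^\infty$ with $h+\zeta\ge c_0>0$ and $|\zeta|_4\le M$. For $|\alpha|\le n$ and every vector field $v$,
\begin{gather}
C^{-1}|\psi|_X^2\le(\G\psi,\psi)+|\psi|_0^2\le C|\psi|_X^2,\label{e1}\\
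|\p(D)^{-1}\G\psi|_n\le C\big(|\psi|_{X^n}+|\zeta|_{n+3}|\psi|_X\big),\label{e2}\\
|[\partial^\alpha,\G]\psi|_0\le C\big(|\psi|_{X^n}+|\zeta|_{n+4}|\psi|_X\big),\qquad|\p(D)^{-1}[\partial_j,\G]\psi|_0\le C|\psi|_X,\label{e3}\\
|(\G\psi,v\cdot\nabla\psi)|\le C|v|_5|\psi|_X^2 .\label{e4}
\end{gather}
Moreover, $\G$ depends smoothly on $\zeta$, and
\begin{equation}\label{e5}
d\G(\dot\zeta)\psi=-\G(\mu B\dot\zeta)-\nabla\cdot(V\dot\zeta),\qquad|(d\G(\dot\zeta)\psi,\psi)|\le C|\dot\zeta|_3|\psi|_X^2 .
\end{equation}
\end{lemma}

\begin{proof}
We straighten the fluid with the map $(x,z)\mapsto(x,z+s\zeta(x))$, $s=1+z/h$, defined on $\R^d\times(-h,0)$. Let $\nabla_\mu=(\nabla,\mu^{-1/2}\partial_z)$ and $J=1+\zeta/h$, and denote by $\phi_-$ and $\phi_+$ the traces at $z=-h$ and $z=0$. The energy in \eqref{dnL} becomes
\[
\af(\phi,\phi')=\int P\nabla_\mu\phi\cdot\nabla_\mu\phi'+(\Lambda\phi_-,\phi'_-),\qquad
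P=\begin{pmatrix}JI&-\sqrt\mu s\nabla\zeta\\-\sqrt\mu s\nabla\zeta^T&(1+\mu s^2|\nabla\zeta|^2)/J\end{pmatrix},
\]
and $P$ is uniformly elliptic. Put $\nn\phi_n=\sum_{|\alpha|\le n}\|(\partial^\alpha\phi,\nabla_\mu\partial^\alpha\phi)\|_{L^2}$. The inequality $\sup|f|^2\le C\int(\rho|f|^2+\rho^{-1}|f'|^2)$ on $(-h,0)$, applied to $\hat\phi(\xi,\cdot)$ with $\rho=1+\sqrt\mu\jb\xi$, gives $|\phi_\pm|_X\le C\nn\phi_0$. Conversely, $\psi^\dagger=e^{z\sqrt\mu|D|}\psi$ satisfies $\nn{\psi^\dagger}_0\le C|\psi|_X$. So $\af$ is bounded, and by Poincar\'e's inequality $\nn\phi_0^2\le C(\af(\phi,\phi)+|\phi_+|_0^2)$. This proves \eqref{e1}. The minimizer $\phi$ satisfies $\nn\phi_0\le C|\psi|_X$ and
\begin{equation}\label{weak}
\af(\phi,\phi')=(\G\psi,\phi'_+)\quad\text{for all }\phi'\in H^1 .
\end{equation}

Differentiating \eqref{weak}, which is justified by difference quotients, we get
\begin{gather*}
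\af(\partial^\alpha\phi,\phi')+R_\alpha(\phi')=(\partial^\alpha\G\psi,\phi'_+),\\
R_\alpha(\phi')=\int[\partial^\alpha,P]\nabla_\mu\phi\cdot\nabla_\mu\phi'+([\partial^\alpha,S]\phi_-,\phi'_-).
\end{gather*}
The horizontal derivatives of $P$ of order at most $n$ are bounded by $C(1+|\zeta|_{n+3})$. By interpolation, for $1\le|\alpha|\le n$,
\[
|R_\alpha(\phi')|\le C\big(\nn\phi_{n-1}+|\zeta|_{n+3}\nn\phi_0\big)\nn{\phi'}_0 .
\]
The choice $\phi'=\partial^\alpha(\phi-\psi^\dagger)$ and an induction on $n$ give
\begin{equation}\label{phin}
\nn\phi_n\le C\big(|\psi|_{X^n}+|\zeta|_{n+3}|\psi|_X\big),
\end{equation}
and \eqref{e2} follows. If $\phi'$ is the minimizer with trace $\psi'$, then $\af(\partial^\alpha\phi,\phi')=(\G\partial^\alpha\psi,\psi')$, so $([\partial^\alpha,\G]\psi,\psi')=R_\alpha(\phi')$. Therefore
\[
|[\partial^\alpha,\G]\psi|_{-1}\le|\p(D)^{-1}[\partial^\alpha,\G]\psi|_0\le C\big(|\psi|_{X^{n-1}}+|\zeta|_{n+3}|\psi|_X\big).
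\]
This contains the second estimate in \eqref{e3}. The first one follows from the identity $\partial_j[\partial^\alpha,\G]=[\partial_j\partial^\alpha,\G]-[\partial_j,\G]\partial^\alpha$.

For \eqref{e4}, take $\phi'=v\cdot\nabla\phi$ in \eqref{weak}. After one integration by parts in $x$, the volume integral and the term with $S$ are bounded by $C|v|_3\nn\phi_0^2$. With $f=\phi_-$, the remaining term is
\[
(\lambda(D)f,v\cdot\nabla f)=c_d\iint i\hat v(\xi-\eta)\cdot\big(\eta\lambda(\xi)-\xi\lambda(\eta)\big)\hat f(\eta)\overline{\hat f(\xi)}\,d\xi\,d\eta .
\]
Since $|\nabla\lambda(\xi)|\le K_0\p(\xi)^2/\jb\xi$, we have $|\eta\lambda(\xi)-\xi\lambda(\eta)|\le C\jb{\xi-\eta}^3\p(\xi)\p(\eta)$. Young's inequality gives the bound $C|v|_5|f|_X^2$.

Finally, $\phi$ depends smoothly on $\zeta$ because $P$ does, and $(d\G(\dot\zeta)\psi,\psi)=\int dP(\dot\zeta)\nabla_\mu\phi\cdot\nabla_\mu\phi$. This gives the estimate in \eqref{e5}. In the physical variables, the derivative of $\Phi$ solves the same equation with the same bottom condition, and its surface value is $-\mu B\dot\zeta$. Differentiating $\G\psi=(\mu^{-1}\partial_z\Phi-\nabla\zeta\cdot\nabla\Phi)_{|z=\zeta}$ and using $\mu^{-1}\partial_z^2\Phi=-\Delta\Phi$ gives the formula.
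\end{proof}

By \eqref{e5}, the derivatives of $F$, $B$ and $V$ with respect to $U$ are built from $\G$, horizontal derivatives, products and smooth functions. So \eqref{e2} and the Moser inequalities give an absolute integer $r$ such that, for $j\le3$, $h+\zeta\ge c_0$ and $|U|_r\le M$,
\begin{equation}\label{tame}
|d^jF(U)(Z_1,\dots,Z_j)|_n\le C\Big((1+|U|_{n+r})\prod_i|Z_i|_r+\sum_i|Z_i|_{n+r}\prod_{i'\ne i}|Z_{i'}|_r\Big).
\end{equation}
The same holds for $B$ and $V$. We allow $r$ to increase finitely many times below.

\begin{prop}\label{lin}
Let $U$ be smooth, with $h+\zeta\ge c_0$, $a\ge c_0$ and $T+\|U\|_{2,r}\le M$. For $f\in C^1([0,T];H^\infty)$, the problem $\partial_tZ=dF(U)Z+f$, $Z(0)=0$, has a unique smooth solution, and
\[
\|Z\|_{2,n}\le C\big(\|f\|_{1,n+r}+\|U\|_{2,n+r}\|f\|_{1,r}\big).
\]
\end{prop}

\begin{proof}
Write $Z=(\dot\zeta,\dot\psi)$ and $w=\dot\psi-\mu B\dot\zeta$. The first component of $dF(U)Z$ is $dF_1=\G w-\nabla\cdot(V\dot\zeta)$ by \eqref{e5}. The second one is $-\dot\zeta-V\cdot\nabla\dot\psi+\mu B(dF_1+V\cdot\nabla\dot\zeta)$. Hence the problem is the case $\nu=0$ of
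\[
\partial_t\dot\zeta+\nabla\cdot(V\dot\zeta)-\G w=\nu\Delta\dot\zeta+f_1,\qquad
\partial_tw+V\cdot\nabla w+a\dot\zeta=\nu\Delta w+f_2-\mu Bf_1 .
\]
For fixed $\mu$, $\G$ has order one by \eqref{e2}. So for $0<\nu\le1$ this system is solved in $H^\infty$ by Duhamel's formula. For $0\le\nu\le1$, consider the energy
\[
\mathcal E_n=\sum_{|\alpha|\le n}(a\partial^\alpha\dot\zeta,\partial^\alpha\dot\zeta)+((\G+1)\partial^\alpha w,\partial^\alpha w),
\]
which is equivalent to $|\dot\zeta|_n^2+|w|_{X^n}^2$. In $d\mathcal E_n/dt$, the terms $\pm2(a\partial^\alpha\dot\zeta,\G\partial^\alpha w)$ cancel. The transport terms are $O(\mathcal E_n)$ by integration by parts and \eqref{e4}, and so are the terms with $\partial_ta$ and $\partial_t\G$, by \eqref{e5}. The viscous terms are at most $C\mathcal E_n$, since \eqref{e1} and \eqref{e3} give
\[
((\G+1)u,\Delta u)\le-C^{-1}|\nabla u|_X^2+C|u|_X|\nabla u|_X\le C|u|_X^2,
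\]
and $(au,\Delta u)\le C|u|_0^2$. There remain the commutators $[\partial^\alpha,\G]w$ and $\partial^\alpha\nabla\cdot(V\dot\zeta)-V\cdot\nabla\partial^\alpha\dot\zeta$, to be estimated in $L^2$, and $[\partial^\alpha,a]\dot\zeta$ and $[\partial^\alpha,V]\cdot\nabla w$, to be estimated in $X$. By \eqref{e3}, Leibniz' rule and interpolation, each is at most $C(\mathcal E_n^{1/2}+\|U\|_{2,n+r}\mathcal E_0^{1/2})$. Thus
\begin{equation}\label{en}
\frac{d\mathcal E_0}{dt}\le C(\mathcal E_0+|f|_1^2),\qquad
\frac{d\mathcal E_n}{dt}\le C\big(\mathcal E_n+|f|_{n+r}^2+\|U\|_{2,n+r}^2(\mathcal E_0+|f|_r^2)\big).
\end{equation}
Gronwall's lemma gives uniqueness and bounds independent of $\nu$, and we let $\nu\to0$. The time derivatives of $Z$ are then estimated from the equation and \eqref{tame}.
\end{proof}

We can now show that every approximate solution is close to an exact one.

\begin{thm}\label{stab}
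Let $U_*$ be smooth on $[0,T]$, with $h+\zeta_*\ge c_0$ and $a\ge c_0$, and let $R=\partial_tU_*-F(U_*)$. There are $\rho>0$ and $C_n$, depending only on $h$, $c_0$, $(K_n)$ and on upper bounds for $T$ and for the norms of $U_*$, with the following property. If $\|R\|_{1,r}\le\rho$, then \eqref{ww} has a unique smooth solution $U$ on $[0,T]$ with $U(0)=U_*(0)$, and
\[
\|U-U_*\|_{2,n}\le C_n\|R\|_{1,n+r}\qquad(n\ge0).
\]
\end{thm}

\begin{proof}
Let $\cP(W)=\partial_t(U_*+W)-F(U_*+W)$ for $W(0)=0$. If $\|W\|_{2,2r}$ is small, $U_*+W$ satisfies both lower bounds with $c_0/2$. By \eqref{tame} and Proposition \ref{lin}, Lemma \ref{nm} applies. It gives $W$ with $\cP(W)=0$ and $\|W\|_{2,n}\le C\|R\|_{1,r}^{1/2}$ for all $n$. By Taylor's formula, $\|\cP'(0)W+R\|_{1,n}\le C\|W\|_{2,n+r}^2\le C\|R\|_{1,r}$. Proposition \ref{lin} then gives the stated estimate.

The difference $Z$ between another smooth solution and $U$ solves the equation linearized at $U$, with a source such that $|f|_1\le C|Z|_{r+1}^2\le C|Z|_0|Z|_{2r+2}$. The first inequality in \eqref{en} yields $Z=0$.
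\end{proof}

\begin{remark}\label{lwp}
Theorem \ref{stab} contains local wellposedness for data in $H^\infty$ with $\zeta>-h$ and $\inf a_{|t=0}>0$. Indeed, if $U_*$ is the Taylor polynomial of degree two in $t$ given by the equation, then $\|R\|_{1,r}=O(T)$.
\end{remark}

\section{The effective bottom}\label{s3}

In this section horizontal lengths are measured in units of the depth, that is, $\mu=1$. Let $\DD_\gamma=\{(x,z):b(x/\gamma)<z<-h\}$, an open set, and define $L_\gamma$ by
\[
(L_\gamma f,f)=\min\Big\{\int_{\DD_\gamma}|\nabla\Phi|^2+|\partial_z\Phi|^2:\ \Phi\in H^1(\DD_\gamma),\ \Phi_{|z=-h}=f\Big\}.
\]
Each vertical line meets $\DD_\gamma$ in a segment of length at most $H$ that reaches $z=-h$. So Poincar\'e's inequality holds in the vertical direction, uniformly in $\gamma$. Comparison with the flat bottoms at depths $1$ and $H$ gives $l_-(D)\le L_\gamma\le l_+(D)$, where
\[
l_-(k)=|k|\tanh(\delta|k|),\qquad l_+(k)=|k|\tanh((H-h)|k|),\qquad l_+-l_-\le C|k|^2e^{-\delta|k|}.
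\]
By the Cauchy--Schwarz inequality for the nonnegative operator $S_\gamma=L_\gamma-l_-(D)$,
\begin{equation}\label{smooth}
|(S_\gamma f,g)|\le C\,|e^{-\delta|D|/4}f|_0\,|e^{-\delta|D|/4}g|_0 .
\end{equation}

\subsection{The cell problem}

Let $\HH$ be the $L^2$ space of $\{(z,\omega):b(\omega)<z<-h\}$ for $dz\otimes\PP$, with norm $\|\cdot\|$ and product $\jb{\cdot,\cdot}$. Its elements are extended by zero. Let $\W$ be the set of $u\in\HH$ whose realization $(y,z)\mapsto u(z,\tau_y\omega)$ has almost surely a weak gradient in $\DD_1$, this gradient being the realization of some $(\nabla_yu,\partial_zu)\in\HH^{d+1}$. We set
\[
\Gamma=\{(u,\nabla_yu,\partial_zu):u\in\W\},\qquad\NN=\{u\in\W:\nabla_yu=0\}.
\]
We denote by $\W_0$ and $\NN_0$ the subspaces where $u=0$ at $z=-h$. On $\W_0$ we have $\|u\|\le C\|\partial_zu\|$. The next lemma replaces any regularity of the bottom.

\begin{lemma}\label{dual}
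The space $\Gamma$ is closed. If $(\sigma_0,\sigma)\in\HH\times\HH^{d+1}$ is orthogonal to $\Gamma$, then almost surely
\begin{equation}\label{path}
\int_{\DD_1}\sigma_0\Phi+\sigma\cdot\nabla_{y,z}\Phi=0\quad\text{for all }\Phi\in H^1(\DD_1)\text{ with bounded support}.
\end{equation}
\end{lemma}

\begin{proof}
Let $\xi\in C_c^\infty(\R^d\times(-H,-h))^{d+1}$ and let $E$ be an event on which $\operatorname{supp}\xi\subset\DD_1$. Put
\[
t_{\xi,E}(z,\omega)=\int(\operatorname{div}\xi,\xi)(y,z)\,\one_E(\tau_{-y}\omega)\,dy\ \in\HH^{d+2}.
\]
By stationarity, $\jb{(u,\Psi),t_{\xi,E}}=\E[\one_E\int_{\DD_1}u\operatorname{div}\xi+\Psi\cdot\xi]$. Weak gradients can be tested on a countable family of fields $\xi$. So $\Gamma$ is the orthogonal complement of the $t_{\xi,E}$. Hence $\Gamma$ is closed, and $\Gamma^\perp$ is their closed span.

The realization of $t_{\xi,E}$ is the integral, over the $y'$ such that $\tau_{y'}\omega\in E$, of the translates $(\operatorname{div}\xi,\xi)(\cdot-y',\cdot)$. Each of these has compact support in $\DD_1$, so $t_{\xi,E}$ satisfies \eqref{path}. Convergence in $\HH$ implies, along a subsequence, almost sure convergence of the realizations in $L^2$ of bounded sets. So \eqref{path} passes to the closed span.
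\end{proof}

Let $\Pi$ be the orthogonal projection of $\HH^d$ onto $(\nabla_y\W)^\perp$. By a cutoff in $z$, $\nabla_y\W_0$ has the same closure as $\nabla_y\W$. To describe $\Pi$, let $O_z=\{y:b(y)<z\}$. Let $\W_z$ be the set of $v\in L^2(\{b<z\})$ whose realizations have a weak gradient $\nabla_yv$ in $O_z$, with $\nabla_yv\in L^2(\{b<z\})^d$. Let $\Sigma_z\subset L^2(\Omega)^d$ consist of the fields that vanish on $\{b\ge z\}$ and are orthogonal to $\nabla_y\W_z$, and let $\Pi_z$ be the orthogonal projection onto $\Sigma_z$. The \emph{effective conductivity} of $O_z$ is the symmetric matrix defined by
\[
k\cdot A(z)k=\E|\Pi_zk|^2=\inf_{v\in\W_z}\E\big[\one_{b<z}|k+\nabla_yv|^2\big].
\]
For $z>-1$ we have $O_z=\R^d$ and $A(z)=I$.

\begin{lemma}\label{level}
For $w\in\HH^d$ we have $(\Pi w)(z)=\Pi_zw(z)$ for almost every $z$.
\end{lemma}

\begin{proof}
We must show that $\sigma\perp\nabla_y\W$ if and only if $\sigma(z)\in\Sigma_z$ for almost every $z$. The condition is sufficient by Fubini's theorem. Conversely, if $v\in\W_{z'}$ and $g$ is smooth and supported in $\{z<z'\}$, then $g(z)v\in\W$. So $\sigma(z)\in\Sigma_{z'}$ for almost every $z$ and all rational $z'>z$. The spaces $\Sigma_z$ increase with $z$ in a separable Hilbert space. Hence $\Sigma_z=\bigcap_{z'>z}\Sigma_{z'}$ outside a countable set of levels.
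\end{proof}

We define
\begin{align}
m(k)&=\min\Big\{\int_{-H}^{-1}\E\big[|\partial_zu|^2+|\Pi_z(ku)|^2\big]dz:\ u\in\NN,\ u=1\text{ for }z\ge-1\Big\},\label{defm}\\
l(k)&=\min\big\{\|\partial_zu\|^2+\|\Pi(ku)\|^2:\ u\in1+\NN_0\big\}.\label{defl}
\end{align}
By ergodicity, an element of $\NN$ is a deterministic function $\varphi(z)$ for $z>-1$. Therefore
\begin{equation}\label{lm}
l(k)=\min_{\varphi(-h)=1}\ \int_{-1}^{-h}(\varphi'^2+|k|^2\varphi^2)\,dz+m(k)\varphi(-1)^2 .
\end{equation}
In other words, imposing $m(D)$ at $z=-1$ amounts to imposing $l(D)$ at $z=-h$. For periodic bottoms we shall also need, with $u$ complex valued,
\[
l_\gamma(k)=\min\big\{\|\partial_zu\|^2+\|\gamma^{-1}\nabla_yu+iku\|^2:\ u\in1+\W_0\big\}.
\]

\begin{lemma}\label{symb}
The functions $l$ and $l_\gamma$ are even, of class $C^\infty$, and lie between $l_-$ and $l_+$. With constants independent of $\gamma$,
\begin{gather}
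|\nabla(l-l_-)|+|\nabla(l_\gamma-l_-)|\le C|k|e^{-\delta|k|/4},\label{grad}\\
l(k)=k\cdot(\delta I+A_*)k+O(|k|^4),\qquad m(k)=k\cdot A_*k+O(|k|^4),\label{low}\\
l_\gamma(k)=k\cdot A_\gamma k+O(|k|^3),\qquad A_\gamma\to\delta I+A_*\ \text{ as }\gamma\to0.\label{lowg}
\end{gather}
\end{lemma}

\begin{proof}
The functionals are coercive and polynomial in $k$, so the minimizer $u_k$ is unique and depends smoothly on $k$. Evenness is clear, by conjugation for $l_\gamma$. Deterministic test functions give the upper bound $l_+$. Keeping only the layer $z>-1$ and using Jensen's inequality gives the lower bound $l_-$. In particular $\|u_k\|^2\le C\jb k$ by Poincar\'e's inequality.

Let $s$ be $l-l_-$ or $l_\gamma-l_-$. We use $u_k$ as a test function at $k+\eta$. Since $l_-$ has a bounded Hessian, we get
\[
0\le s(k+\eta)\le s(k)+\nabla s(k)\cdot\eta+C\jb k|\eta|^2\qquad(\eta\in\R^d).
\]
Hence $|\nabla s|^2\le C\jb k\,s\le C\jb k|k|^2e^{-\delta|k|}$, which is \eqref{grad}.

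The choice $u=1$ gives $l(k)\le\|\Pi k\|^2=k\cdot(\delta I+A_*)k$. For $u=1+u'$, the functional is at least $\|\Pi k\|^2+\|\partial_zu'\|^2-C|k|^2\|\partial_zu'\|\ge\|\Pi k\|^2-C|k|^4$. The same argument applies to $m$.

Finally, define $k\cdot A_\gamma k$ like $l_\gamma(k)$, with $iku$ replaced by $ik$. In both problems the minimizer satisfies $\|u-1\|\le C\|\partial_zu\|\le C|k|$. So the square roots of the two minima differ by at most $C|k|^2$, and both are at most $C|k|$. Writing $u=1+i\gamma v$, we see that $k\cdot A_\gamma k=\min_{v\in\W_0}(\gamma^2\|\partial_zv\|^2+\|k+\nabla_yv\|^2)$, which decreases to $\|\Pi k\|^2$.
\end{proof}

\subsection{Convergence of the bottom operator}

\begin{prop}\label{hom}
Almost surely, $L_\gamma f\to l(D)f$ in $H^{-1/2}$ as $\gamma\to0$, for every $f\in H^{1/2}$.
\end{prop}

\begin{proof}
Fix countable dense subsets of $\Gamma^\perp$, $(\nabla_y\W)^\perp$, $\NN_0$ and $\W_0$, the last two for the graph norm. Let $\mathcal C$ be a countable dense subset of $\HH$ that contains their components and derivatives, the constant $1$, and a dense family of deterministic functions of $z\in(-1,-h)$. Write $w^\gamma(x,z)=w(z,\tau_{x/\gamma}\omega)$. By the ergodic theorem \cite[Chapter 7]{JKO}, almost surely
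\begin{equation}\label{birk}
\int_{\DD_\gamma}\eta(x)\,w^\gamma w'^\gamma\longrightarrow\jb{w,w'}\int\eta\qquad\text{for all }w,w'\in\mathcal C,\ \eta\in C_c(\R^d).
\end{equation}
We fix an $\omega$ for which \eqref{birk} holds, and for which \eqref{path} holds for the chosen elements of $\Gamma^\perp$ and for $(0,\sigma,0)$ with $\sigma$ among the chosen elements of $(\nabla_y\W)^\perp$.

\emph{Upper bound.} Let $f\in C_c^\infty$. Take finite sums $u=\sum f_j(x)u_j$ and $v=\sum g_j(x)v_j$, with $f_j,g_j\in C_c^\infty$ and with $u_j\in\NN_0$, $v_j\in\W_0$ in the chosen subsets. By \eqref{birk}, the energy of $f+\sum f_ju_j^\gamma+\gamma\sum g_jv_j^\gamma$ tends to
\[
\int\|\partial_zu\|^2+\|\nabla f+\nabla u+\nabla_yv\|^2\,dx .
\]
The infimum over $v$ replaces the last term by $\|\Pi(\nabla f+\nabla u)\|^2$. The sums $u$ are dense in $H^1(\R^d;\NN_0)$, so we may take $\hat u(k)=\hat f(k)(u_k-1)$, where $u_k$ is the minimizer in \eqref{defl}. This gives
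\begin{equation}\label{sup}
\limsup\,(L_\gamma f,f)\le(l(D)f,f).
\end{equation}
The inequality extends to $f\in H^{1/2}$ because $0\le L_\gamma\le|D|$.

\emph{Lower bound.} Let $f_\gamma\rightharpoonup f$ weakly in $H^{1/2}$ along a sequence $\gamma\to0$. We claim that
\begin{equation}\label{inf}
\liminf\,(L_\gamma f_\gamma,f_\gamma)\ge(l(D)f,f).
\end{equation}
The minimizers $\Phi_\gamma$ are bounded in $H^1(\DD_\gamma)$. Pass to a subsequence that realizes the lower limit. By \eqref{birk} and a diagonal argument, we may assume that there are $u,q\in L^2(\R^d;\HH)$ and $\mathbf p\in L^2(\R^d;\HH^d)$ such that
\[
\int_{\DD_\gamma}(\Phi_\gamma,\nabla\Phi_\gamma,\partial_z\Phi_\gamma)\,\eta\,w^\gamma\longrightarrow\int\eta\,\jb{(u,\mathbf p,q),w}\,dx\qquad(w\in\mathcal C,\ \eta\in C_c^\infty),
\]
and $\int(\|\mathbf p\|^2+\|q\|^2)\,dx\le\lim(L_\gamma f_\gamma,f_\gamma)$.

Let $(\sigma_0,\sigma_y,\sigma_z)$ be one of the chosen elements of $\Gamma^\perp$. After rescaling, \eqref{path} gives
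\[
\int_{\DD_\gamma}\sigma_0^\gamma\,\eta\Phi_\gamma+\gamma\,\sigma_y^\gamma\cdot\nabla(\eta\Phi_\gamma)+\sigma_z^\gamma\,\eta\,\partial_z\Phi_\gamma=0 .
\]
In the limit, $\jb{\sigma_0,u(x)}+\jb{\sigma_z,q(x)}=0$ for almost every $x$. So $(u,0,q)(x)\in\Gamma$, that is, $u(x)\in\NN$ and $q=\partial_zu$. For $z>-1$, $u$ is deterministic, so it is the weak limit of $\Phi_\gamma$ in $H^1(\R^d\times(-1,-h))$. Hence $u=f$ at $z=-h$.

Next, for the chosen $\sigma\in(\nabla_y\W)^\perp$, \eqref{path} gives $\int_{\DD_\gamma}\sigma^\gamma\cdot\nabla(\eta\Phi_\gamma)=0$. In the limit, $\jb{\sigma,\mathbf p}=\sum_j\partial_{x_j}\jb{\sigma_j,u}$. After a Fourier transform in $x$, this says that $\Pi\hat{\mathbf p}(k)=i\Pi(k\hat u(k))$ for almost every $k$. Therefore
\[
\int\|\mathbf p\|^2+\|q\|^2\,dx\ge\int\|\Pi(k\hat u)\|^2+\|\partial_z\hat u\|^2\,dk\ge\int l(k)|\hat f(k)|^2\,dk,
\]
which proves \eqref{inf}.

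\emph{Conclusion.} By \eqref{sup} and \eqref{inf}, $(L_\gamma f,f)\to(l(D)f,f)$. By polarization, $L_\gamma f\rightharpoonup l(D)f$ weakly. If $g_\gamma\rightharpoonup0$ in $H^{1/2}$, then \eqref{inf} applied to $f-tg_\gamma$ gives $\limsup(L_\gamma f,g_\gamma)\le Ct$ for every $t>0$. The choice $g_\gamma=\jb D^{-1}(L_\gamma-l(D))f$ shows that the convergence is strong.
\end{proof}

\subsection{The symbol $m$ and the percolation of the level sets}

Recall that $\theta(z)$ is the probability that the origin lies in an unbounded component of $O_z$. We introduce the following condition.
\begin{itemize}
\item[(U)] For almost every $z<-1$, every random variable whose realizations are constant on each component of $O_z$ takes one deterministic value on all the unbounded components.
\end{itemize}
By ergodicity, (U) holds if $O_z$ has at most one unbounded component. It also holds if $b$ is periodic and the unbounded components of $O_z$ are lattice translates of each other.

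\begin{thm}\label{structure}
\begin{enumerate}
\item We have $0\le A(z)\le\theta(z)I$, and $m\equiv0$ if and only if $A_*=0$. This is always the case when $d=1$.
\item Under \textup{(U)}, $m$ is given by \eqref{formula}.
\item There is no $H'>1$ such that $m(k)=|k|\tanh((H'-1)|k|)$ for all $k$. So the effective system is a water waves system over a flat bottom only if $m\equiv0$, and the bottom is then $z=-1$.
\end{enumerate}
\end{thm}

\begin{proof}
We first show that bounded components carry no flux. Let $w\in L^2(\Omega)^d$ be constant on each component of $O_z$, and zero on the unbounded ones. On each component of diameter at most $R$, with barycenter $c$, put $v(y)=w\cdot(y-c)$; elsewhere put $v=0$. Then $v\in\W_z$, and $\nabla_yv\to\one_{b<z}w$ in $L^2$ as $R\to\infty$. Hence
\begin{equation}\label{lake}
\Pi_zw=0 .
\end{equation}

(1) Applying \eqref{lake} to $k$ restricted to the bounded components gives $A\le\theta I$. We have $m(k)\le k\cdot A_*k$, by the choice $u=1$. With \eqref{low}, this proves the equivalence. If $d=1$ and $z<-1$, the set $\{b>z\}$ is almost surely unbounded in both directions, so $\theta(z)=0$.

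(2) Let $u\in\NN$. For almost every $z$, $u(z,\cdot)$ is constant on each component of $O_z$. Let $\varphi(z)$ be its value on the unbounded ones, chosen arbitrarily if $\theta(z)=0$. By \eqref{lake},
\begin{equation}\label{horiz}
\E|\Pi_z(ku)|^2=\varphi(z)^2\,k\cdot A(z)k .
\end{equation}
Let $\tilde b$ be the infimum of the levels $z$ at which the origin lies in an unbounded component of $O_z$. It is the bottom obtained by filling all closed depressions. We have $\PP(\tilde b<z)=\theta(z)$ for almost every $z$.

Given $\varphi$ as in \eqref{formula}, extended by $1$, put $u=\varphi(\max(z,\tilde b))$. If a box $Q\times(z_1,z_2)$ has its closure in $\DD_1$, then $Q$ lies in a single component of $O_z$ for each $z\ge z_1$. So $\max(z_1,\tilde b)$ is constant on $Q$. It follows that $u\in\NN$ and $\partial_zu=\varphi'\one_{z>\tilde b}$. By \eqref{horiz}, the functional in \eqref{defm} at $u$ equals the functional in \eqref{formula} at $\varphi$. This gives one inequality.

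Conversely, let $u$ be admissible in \eqref{defm}, and let $z_c=\inf\{z:\theta(z)>0\}$. If $z_c=-1$, both sides of \eqref{formula} vanish. Otherwise, for $z_c<z_1<-1$, the event $\{\tilde b<z_1\}$ has positive probability, and on it $u(z)=\varphi(z)$ for almost every $z>z_1$. Hence $\varphi\in H^1(z_1,-1)$, $\varphi(-1)=1$ and $\partial_zu=\varphi'$ on $\{z>\tilde b\}$. The functional in \eqref{defm} is therefore at least $\int_{z_c}^{-1}(\theta\varphi'^2+(k\cdot Ak)\varphi^2)$. Truncating $\varphi$ to $[0,1]$ does not increase this integral. We then use $\varphi(\max(z,z_1))$ in \eqref{formula} and let $z_1\downarrow z_c$.

(3) Let $0<\varepsilon<H'-1$ and $c=\PP(b\ge-1-\varepsilon)>0$. The test function $u=e^{|k|(z+1)}$ gives
\[
m(k)\le2|k|^2\int_{-\infty}^{-1}\PP(b<z)\,e^{2|k|(z+1)}dz\le|k|\big(1-ce^{-2\varepsilon|k|}\big).
\]
For large $|k|$ this is less than $|k|\tanh((H'-1)|k|)$. For the last assertion, note that the symbol of the effective operator $\G[0]$ is an increasing function of $m(k)$. It is that of the flat bottom of depth $H'$ exactly when $m(k)=|k|\tanh((H'-1)|k|)$, and $H'<1$ is excluded because $m\ge0$.
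\end{proof}

\section{Convergence results}\label{s4}

We return to a general $\mu\in(0,1]$. For $\zeta>-h$, the operator \eqref{dn} is \eqref{dnL} with $\Lambda=\Lambda^{\mu,\gamma}$, where $\Lambda^{\mu,\gamma}$ is $\mu^{-1}L_\gamma$ conjugated by the dilation $x\mapsto\sqrt\mu x$. By \eqref{smooth}, it is a bottom operator with $\lambda(\xi)=\mu^{-1}l_-(\sqrt\mu\xi)$. Its constants depend on $\mu$, but not on $\gamma$ or $\omega$.

By \eqref{lm}, the effective system corresponds to $\Lambda^\mu=\mu^{-1}l(\sqrt\mu D)$. By \eqref{grad}, this is a bottom operator with $S=0$ and with $K_0$ independent of $\mu$. In particular, the effective system is locally wellposed, by Remark \ref{lwp}.

\subsection{The limit at fixed shallowness}

We can now state our main result.

\begin{thm}\label{main}
The following holds almost surely. Let $\mu\in(0,1]$ and $T>0$. Let $U_*=(\zeta_*,\psi_*)$ be any smooth solution on $[0,T]$ of the effective system \eqref{ww}, \eqref{eff}, with $\inf\zeta_*>-1$ and $\inf a>0$. Then, for all small enough $\gamma$, the water waves equations \eqref{ww}, \eqref{dn} have a unique smooth solution $U^{\mu,\gamma}$ on $[0,T]$ with initial data $U_*(0)$, and
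\[
\lim_{\gamma\to0}\|U^{\mu,\gamma}-U_*\|_{2,n}=0\qquad\text{for every }n .
\]
\end{thm}

\begin{proof}
We work on the event where Proposition \ref{hom} holds for all rational $h$, and we choose a rational $h\in(0,1)$ with $\inf\zeta_*>-h$. Denote by $\G^\gamma$ and $\G$ the operators at $\zeta_*(t)$ associated with $\Lambda^{\mu,\gamma}$ and $\Lambda^\mu$. Let $\phi(t)$ be the minimizer for $\G$ with trace $\psi_*(t)$, and let $\phi'$ be the minimizer for $\G^\gamma$ with trace $\psi'$. Using \eqref{weak} for each operator, we get
\[
((\G^\gamma-\G)\psi_*,\psi')=((\Lambda^{\mu,\gamma}-\Lambda^\mu)\phi_-,\phi'_-),\qquad|\phi'_-|_X\le C|\psi'|_X .
\]
For fixed $\mu$, $X=H^{1/2}$, and $\{\phi_-(t):0\le t\le T\}$ is compact in this space. Proposition \ref{hom} shows that $(\G^\gamma-\G)\psi_*\to0$ in $C([0,T];H^{-1/2})$. By \eqref{tame}, this family is bounded in $C^2([0,T];H^n)$ for all $n$. By interpolation, it tends to zero in $C^1([0,T];H^n)$ for all $n$.

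Hence the residual of $U_*$ in the equations over the rough bottom tends to zero in every norm $\|\cdot\|_{1,n}$. Also, the Rayleigh--Taylor coefficient of $U_*$ computed with $\G^\gamma$ converges uniformly to $a$. The constants of Theorem \ref{stab} do not depend on $\gamma$, and the result follows.
\end{proof}

\subsection{The shallow water limit}

\begin{lemma}\label{expan}
Let $U$ be smooth with $h+\zeta\ge c_0$, and let $\Lambda$ be a bottom operator. Then
\[
\|\G\psi+\nabla\cdot((h+\zeta)\nabla\psi)-\Lambda\psi\|_{1,n}\le C\mu,
\]
where $C$ depends only on $n$, $h$, $c_0$, the constants of $\Lambda$ and the norms of $U$.
\end{lemma}

\begin{proof}
We use the notation of the proof of Lemma \ref{ell}. By \eqref{phin}, and by the same argument applied to the time derivative of \eqref{weak}, $\phi$ and $\partial_t\phi$ are bounded in every norm $\nn\cdot_n$. The vertical flux
\[
q=\frac{1+\mu s^2|\nabla\zeta|^2}{\mu J}\,\partial_z\phi-s\nabla\zeta\cdot\nabla\phi
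\]
satisfies, by \eqref{weak},
\[
q(z)=\Lambda\phi_--\nabla\cdot\int_{-h}^z(J\nabla\phi-s\nabla\zeta\,\partial_z\phi)\,dz',\qquad q(0)=\G\psi .
\]
The operator $\Lambda$ is bounded from $H^{n+2}$ to $H^n$, uniformly in $\mu$. So $q$ is bounded in $C^1([0,T];L^2_zH^n_x)$ for all $n$, and $\partial_z\phi=O(\mu)$ in these spaces. Thus $\phi=\psi+O(\mu)$, uniformly in $z$. We insert this in the expression of $q(0)$ and use $hJ=h+\zeta$.
\end{proof}

Since $A_*\ge0$, system \eqref{sv} is symmetrizable hyperbolic in $(\zeta,\nabla\psi)$ as long as $\zeta>-1$.

\begin{thm}\label{shallow}
Let $U_*$ be a smooth solution of \eqref{sv} on $[0,T]$ with $\inf\zeta_*>-1$. Let $U^{\mu,\gamma}$ denote the solution of \eqref{ww}, \eqref{dn} with initial data $U_*(0)$.
\begin{enumerate}
\item There are deterministic constants $\mu_0>0$ and $C_n$ such that, almost surely and for every $\mu\le\mu_0$, $U^{\mu,\gamma}$ exists on $[0,T]$ for all small enough $\gamma$, and
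\[
\limsup_{\gamma\to0}\|U^{\mu,\gamma}-U_*\|_{2,n}\le C_n\mu .
\]
\item Let $b$ be periodic. Along any sequence such that $\mu\to0$ and $\gamma|\log\mu|\to0$, the solution $U^{\mu,\gamma}$ eventually exists on $[0,T]$, and $\|U^{\mu,\gamma}-U_*\|_{2,n}\to0$ for every $n$.
\end{enumerate}
\end{thm}

\begin{proof}
Choose $h$ with $\inf\zeta_*>-h$, and consider bottom operators with constants independent of $\mu$. By \eqref{tame}, $B$ and $V$ evaluated at $U_*$ are bounded. So $a=1+O(\mu)$, and the residual of $U_*$ in the second equation of \eqref{ww} is $O(\mu)$. By Lemma \ref{expan}, the residual in the first equation is
\begin{equation}\label{res}
-\Lambda\psi_*-\nabla\cdot\big((\delta I+A_*)\nabla\psi_*\big)+O(\mu)
\end{equation}
in every norm $\|\cdot\|_{1,n}$.

(1) For $\Lambda=\Lambda^\mu$, the quantity \eqref{res} is $O(\mu)$ by \eqref{low}. By Theorem \ref{stab}, for $\mu\le\mu_0$ the effective system has a solution on $[0,T]$ within $C_n\mu$ of $U_*$. This solution satisfies the assumptions of Theorem \ref{main}, which gives the claim.

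(2) We split $\Lambda^{\mu,\gamma}$ in another way, so that its constants become independent of $\mu$. The domain $\DD_\gamma$ is $\gamma\mathbb Z^d$-periodic. If $\hat f$ is supported in the Brillouin zone $(-\pi/\gamma,\pi/\gamma)^d$, the Bloch components of $f$ are the plane waves $\hat f(k)e^{ik\cdot x}$. The Bloch decomposition of $H^1(\DD_\gamma)$ then gives $(L_\gamma f,f)=\int l_\gamma|\hat f|^2$.

Let $\chi(k)=\chi_0(\gamma|k|)$, where $0\le\chi_0\le1$ is a cutoff equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Then $\chi(D)S_\gamma\chi(D)$ is the Fourier multiplier $\chi^2(l_\gamma-l_-)$, and
\begin{gather*}
L_\gamma=\tilde l_\gamma(D)+S',\qquad\tilde l_\gamma=l_-+\chi^2(l_\gamma-l_-),\\
S'=(1-\chi(D))S_\gamma+\chi(D)S_\gamma(1-\chi(D)).
\end{gather*}
Since $1-\chi$ is supported in $\{|k|\ge1/\gamma\}$, \eqref{smooth} gives
\[
|(S'f,g)|\le Ce^{-\delta/(8\gamma)}\,|e^{-\delta|D|/8}f|_0\,|e^{-\delta|D|/8}g|_0 .
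\]
After rescaling, $\Lambda^{\mu,\gamma}=\lambda(D)+S$ with $\lambda(\xi)=\mu^{-1}\tilde l_\gamma(\sqrt\mu\xi)$ and
\[
|Sf|_n\le C_n\,\mu^{-1-n}e^{-\delta/(8\gamma)}|f|_{-n}.
\]
For each $n$, this constant tends to zero because $\gamma|\log\mu|\to0$. By Lemma \ref{symb}, $|\nabla\tilde l_\gamma|\le C|k|/(1+|k|)$. So the $\Lambda^{\mu,\gamma}$ are bottom operators with the same constants along the sequence.

We have $(1-\chi^2)(l_\gamma-l_-)=O(|k|^3)$ for $\gamma\le1$. So \eqref{lowg} gives $\lambda(\xi)=\xi\cdot A_\gamma\xi+O(\sqrt\mu|\xi|^3)$, with $A_\gamma\to\delta I+A_*$. Hence \eqref{res} tends to zero, and we conclude by Theorem \ref{stab}.
\end{proof}

\section{Examples}\label{s5}

\subsection{Example 1: Two-dimensional waves}

For $d=1$ the limit is the flat bottom through the crests, and the convergence can be quantified.

\begin{prop}\label{rate}
In the setting of Theorem \ref{main}, let $d=1$. Assume that every closed interval of length $\ell$ contains a point $x$ with $b(x/\gamma)\ge-1-\ell$. If $\ell$ is small enough, then $U^{\mu,\gamma}$ exists on $[0,T]$ and $\|U^{\mu,\gamma}-U_*\|_{2,n}\le C_n\ell$. For a periodic bottom one can take $\ell=\gamma$.
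\end{prop}

\begin{proof}
Choose such points $x_j\in[2j\ell,(2j+1)\ell]$. Given $f$, extend it to $-1<z<-h$ by the minimizer for the flat bottom $z=-1$. Its trace at $z=-1$ is $f_1=\operatorname{sech}(\delta D)f$. Let $\bar f_1$ be the function equal on each $(x_j,x_{j+1})$ to the mean of $f_1$ over this interval. Extend further by $f_1$ for $-1-\ell\le z\le-1$, by $\bar f_1$ for $z\le-1-2\ell$, and linearly in $z$ in between. The jumps lie outside $\DD_\gamma$, so this function is in $H^1(\DD_\gamma)$. Its energy below $z=-1$ is at most
\[
2\ell|\partial_xf_1|_0^2+\ell^{-1}|f_1-\bar f_1|_0^2\le C\ell|\partial_xf_1|_0^2 .
\]
Hence $0\le(S_\gamma f,f)\le C\ell|\partial_xf_1|_0^2$, and $\Lambda^{\mu,\gamma}-\Lambda^\mu$ is $O(\ell)$ from $H^{-n}$ to $H^n$ for all $n$.

Let $\phi^\gamma$ and $\phi$ be the minimizers with trace $\psi_*$ for the two operators, and let $\af^\gamma$ be the form associated with $\Lambda^{\mu,\gamma}$. Then $\phi^\gamma-\phi$ vanishes at $z=0$, and
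\[
\af^\gamma(\phi^\gamma-\phi,\phi')+((\Lambda^{\mu,\gamma}-\Lambda^\mu)\phi_-,\phi'_-)=((\G^\gamma-\G)\psi_*,\phi'_+).
\]
Differentiating in $x$ and $t$ as in Lemma \ref{ell}, we obtain $\|(\G^\gamma-\G)\psi_*\|_{1,n}\le C\ell$. Theorem \ref{stab} concludes.
\end{proof}

For the bottom $-1+\beta\cos(\alpha x)$ of \cite[Example 4]{BM}, written in the units of that paper, the solutions of the full equations therefore converge at the rate $1/\alpha$ to those at depth $1-\beta$, and not at depth $1$. This does not contradict the simulations of \cite{BM}. Their model is linear in the bathymetry, and $\cos(\alpha x)$ tends weakly to zero. It shows that the expansion in $\beta$ behind the model is not uniform in $\alpha$.

\subsection{Example 2: Parallel ridges}

Let $d=2$ and let $b=b(y_1)$ be periodic, with one valley per period. Then (U) holds, $\theta(z)=\PP(b<z)$ and $A(z)=\theta(z)\operatorname{diag}(0,1)$ for $z<-1$. Indeed, a constant field across a strip is the gradient of a bounded function, and $\partial_{y_2}v$ has zero mean along the strips. In \eqref{sv}, the waves feel the depth of the crests across the ridges and the mean depth along them. For rectangular grooves of depth $H-1$ that occupy a fraction $\theta$ of the bottom, \eqref{formula} gives
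\[
m(k)=\theta\,|k_2|\tanh((H-1)|k_2|).
\]
This is the kind of anisotropy studied formally and experimentally in \cite{MM}.

\subsection{Example 3: A Gaussian seabed}

\begin{prop}\label{perco}
Let $d=2$ and let $b$ be of class $C^1$ with $\E|\nabla b|^4<\infty$. Assume that there is $z_c<-1$ such that:
\begin{itemize}
\item for $z<z_c$, all the components of $\{b<z\}$ are almost surely bounded;
\item for $z>z_c$, the diameter of the component of $\{b>z\}$ that contains the origin, set to $0$ if there is none, has a finite fourth moment.
\end{itemize}
Then \textup{(U)} holds, $\theta(z)=0$ and $A(z)=0$ for $z<z_c$, and $A(z)$ is positive definite for $z>z_c$. Moreover, for $z_0<-1$, the bottoms $b$ and $\max(b,z_0)$ have the same symbol $m$ if and only if $z_0\le z_c$.
\end{prop}

\begin{proof}
The case $z<z_c$ follows from Theorem \ref{structure}. Let $z_c<z'<z$. Almost surely, all the components of $\{b>z'\}$ are bounded, so those of $\{b\ge z\}$ are compact. If a closed subset of the plane separates two points, then one of its components separates them \cite[Chapter V]{Ne}. The complement of a compact set has only one unbounded component. Hence $O_z$ has at most one unbounded component, and (U) holds.

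Let $c(y)$ be the barycenter of the component of $\{b>z'\}$ that contains $y$. Let $g$ be a smooth function equal to $0$ near $(-\infty,z']$ and to $1$ near $[z,\infty)$. For $k\in\R^2$, set
\[
\Psi(y)=k\cdot y+g(b(y))\,k\cdot(c(y)-y),\qquad\sigma=\nabla^\perp\Psi .
\]
The function $\Psi-k\cdot y$ is stationary. By the moment assumptions, it is square integrable together with its gradient. So $\sigma\in L^2(\Omega)^2$ and $\E\sigma=k^\perp$. Moreover, $\sigma$ is divergence free, and it vanishes near $\{b\ge z\}$, where $\Psi$ is locally constant. For $v\in\W_z$ and $\eta\in C_c^\infty(\R^2)$ we thus have $\int\sigma\cdot\nabla(\eta v)=0$. Taking expectations gives $\E[\sigma\cdot\nabla_yv]=0$. Hence $\sigma\in\Sigma_z$, and $|k|^2=\E[\sigma\cdot\Pi_zk^\perp]$. So $\Pi_zk^\perp\ne0$ for $k\neq0$, and $A(z)$ is positive definite.

Replacing $b$ by $\max(b,z_0)$ preserves (U) and multiplies $\theta$ and $A$ by $\one_{z>z_0}$. If $z_0\le z_c$, \eqref{formula} is unchanged. If $z_0>z_c$, the matrix $A_*$ strictly decreases, so $m$ changes by \eqref{low}.
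\end{proof}

The proposition applies to $b=-2+\frac12(\cos2\pi y_1+\cos2\pi y_2)$, with $z_c=-2$. It also applies to $b=-2+\tanh f$, where $f$ is the centered Gaussian field with covariance $e^{-|y|^2/2}$. This field is smooth and ergodic, and we use two results on it from Rivera and Vanneuville \cite[Section 1]{RV}, stated here for $-f$, which has the same law:
\begin{itemize}
\item for $t\le0$, the set $\{f\le t\}$ has almost surely no unbounded component;
\item for $t>0$, the set $\{f\le t\}$ crosses a given $3R\times R$ rectangle lengthwise with probability at least $1-e^{-cR}$, where $c=c(t)>0$.
\end{itemize}
Four such crossings form a circuit around the origin. So for $t>0$ the diameter of the component of $\{f>t\}$ that contains the origin has an exponential tail. The assumptions hold with $z_c=-2$, the median level of the bottom. By Theorem \ref{main}, the relief below this level has no influence on the limiting nonlinear waves, while filling the bottom up to any higher level changes their speed.

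\appendix
\section{}

We give the version of the Nash--Moser theorem used in Section \ref{s2}. The scheme is the standard one, see \cite{SR}. We include the proof because we need bounds that are uniform in the parameters.

\begin{lemma}\label{nm}
Let $\cP$ be a $C^2$ map, defined on the smooth $W$ with $W(0)=0$ and $\|W\|_{2,2r}\le\rho_0$, with values in $C^1([0,T];H^\infty)$. Assume that $\cP'(W)$ has a right inverse $\Psi(W)$ and that, for all $n$,
\begin{gather*}
\|\cP(W)\|_{1,n}\le C_n(1+\|W\|_{2,n+r}),\\
\|\cP'(W)Z\|_{1,r}\le C_0\|Z\|_{2,2r},\qquad\|\cP''(W)(Z,Z)\|_{1,r}\le C_0\|Z\|_{2,2r}^2,\\
\|\Psi(W)f\|_{2,n}\le C_n\big(\|f\|_{1,n+r}+\|W\|_{2,n+r}\|f\|_{1,r}\big).
\end{gather*}
If $\varepsilon=\|\cP(0)\|_{1,r}$ is small enough, there is $W$ with $\cP(W)=0$ and $\|W\|_{2,n}\le C_n'\sqrt\varepsilon$ for all $n$. The threshold and the constants $C_n'$ depend only on $r$, $\rho_0$ and $(C_n)$.
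\end{lemma}

\begin{proof}
We may assume $\varepsilon>0$. Let $N_0=\varepsilon^{-1/(10r)}\ge2$ and $N_{j+1}=N_j^{3/2}$, and let $\pi_j$ be the projection on the frequencies $\jb\xi\le N_j$. Set
\[
W_0=0,\qquad Z_j=-\Psi(W_j)\cP(W_j),\qquad W_{j+1}=W_j+\pi_jZ_j,\qquad\varepsilon_j=\|\cP(W_j)\|_{1,r}.
\]
We prove by induction that $\varepsilon_j\le N_j^{-10r}$. Assume this up to rank $j$. For $i\le j$ we have $\|Z_i\|_{2,0}\le C\varepsilon_i$, so $\|\pi_iZ_i\|_{2,2r}\le CN_i^{-8r}$. Hence $\|W_{j+1}\|_{2,2r}\le\rho_0$ if $N_0$ is large.

Next, $\|Z_i\|_{2,n}\le C(1+\|W_i\|_{2,n+2r})$, with $C$ depending on $n$. Therefore
\[
1+\|W_{i+1}\|_{2,n+2r}\le CN_i^{2r}(1+\|W_i\|_{2,n+2r}).
\]
Since $N_0\cdots N_{j-1}\le N_j^2$ and $N_j\ge2^{(3/2)^j}$, we get $\|Z_j\|_{2,n}\le C^{j+1}N_j^{4r}\le C'N_j^{5r}$ for every $n$, with $C'$ independent of $j$ and $N_0$. By Taylor's formula,
\begin{align*}
\varepsilon_{j+1}&\le C\|(1-\pi_j)Z_j\|_{2,2r}+C\|\pi_jZ_j\|_{2,2r}^2\\
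&\le CN_j^{-21r}\|Z_j\|_{2,23r}+CN_j^{4r}\varepsilon_j^2\le CN_j^{-16r}.
\end{align*}
For large $N_0$ this is at most $N_j^{-15r}=N_{j+1}^{-10r}$, which closes the induction.

Finally, $\|Z_j\|_{2,n}\le C\|Z_j\|_{2,0}^{2/3}\|Z_j\|_{2,3n}^{1/3}\le CN_j^{-5r}$. So $W_j$ converges in every norm to a zero $W$ of $\cP$, and $\|W\|_{2,n}\le CN_0^{-5r}=C\sqrt\varepsilon$.
\end{proof}

\begin{thebibliography}{99}
\footnotesize
\bibitem{ABZ} T. Alazard, N. Burq and C. Zuily, On the Cauchy problem for gravity water waves, \emph{Invent. Math.} 198 (2014), 71--163.
\bibitem{ASL} B. Alvarez-Samaniego and D. Lannes, Large time existence for 3D water-waves and asymptotics, \emph{Invent. Math.} 171 (2008), 485--541.
\bibitem{AP} J. M. Arrieta and M. C. Pereira, The Neumann problem in thin domains with very highly oscillatory boundaries, \emph{J. Math. Anal. Appl.} 404 (2013), 86--104.
\bibitem{dB} A. de Bouard, W. Craig, O. D\'iaz-Espinosa, P. Guyenne and C. Sulem, Long wave expansions for water waves over random topography, \emph{Nonlinearity} 21 (2008), 2143--2178.
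\bibitem{BM} A. Bouharguane and B. Melinand, A splitting method for deep water with bathymetry, arXiv:1606.01630.
\bibitem{BC} R. Brizzi and J.-P. Chalot, Boundary homogenization and Neumann boundary value problem, \emph{Ricerche Mat.} 46 (1997), 341--387.
\bibitem{CGNS} W. Craig, P. Guyenne, D. P. Nicholls and C. Sulem, Hamiltonian long-wave expansions for water waves over a rough bottom, \emph{Proc. R. Soc. A} 461 (2005), 839--873.
\bibitem{CLS} W. Craig, D. Lannes and C. Sulem, Water waves over a rough bottom in the shallow water regime, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 29 (2012), 233--259.
\bibitem{CS} W. Craig and C. Sulem, Numerical simulation of gravity waves, \emph{J. Comput. Phys.} 108 (1993), 73--83.
\bibitem{GL} A. Gloria and D. Lee, Consistency analysis for combined homogenization and shallow water limit of water waves, arXiv:2605.05869.
\bibitem{JKO} V. V. Jikov, S. M. Kozlov and O. A. Oleinik, \emph{Homogenization of differential operators and integral functionals}, Springer, 1994.
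\bibitem{La05} D. Lannes, Well-posedness of the water-waves equations, \emph{J. Amer. Math. Soc.} 18 (2005), 605--654.
\bibitem{La13} D. Lannes, \emph{The water waves problem: mathematical analysis and asymptotics}, Math. Surveys Monogr. 188, AMS, 2013.
\bibitem{MM} A. Maurel, J.-J. Marigo, P. Cobelli, P. Petitjeans and V. Pagneux, Revisiting the anisotropy of metamaterials for water waves, \emph{Phys. Rev. B} 96 (2017), 134310.
\bibitem{NK} J. Nevard and J. B. Keller, Homogenization of rough boundaries and interfaces, \emph{SIAM J. Appl. Math.} 57 (1997), 1660--1686.
\bibitem{Ne} M. H. A. Newman, \emph{Elements of the topology of plane sets of points}, 2nd ed., Cambridge University Press, 1951.
\bibitem{Pa} M. O. Paulsen, The shallow-water limit of linear water waves over a discontinuous bottom, arXiv:2609.10170.
\bibitem{PMC} K. Pham, A. Maurel and A. Chabchoub, Homogenized Korteweg--de Vries and Boussinesq models for anisotropic propagation of solitary waves over a structured bathymetry, \emph{J. Fluid Mech.} 1024 (2025), A43.
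\bibitem{RV} A. Rivera and H. Vanneuville, The critical threshold for Bargmann--Fock percolation, \emph{Ann. H. Lebesgue} 3 (2020), 169--215.
\bibitem{RP} R. R. Rosales and G. C. Papanicolaou, Gravity waves in a channel with a rough bottom, \emph{Stud. Appl. Math.} 68 (1983), 89--102.
\bibitem{SR} X. Saint Raymond, A simple Nash--Moser implicit function theorem, \emph{Enseign. Math.} 35 (1989), 217--226.
\bibitem{Za} V. E. Zakharov, Stability of periodic waves of finite amplitude on the surface of a deep fluid, \emph{J. Appl. Mech. Tech. Phys.} 9 (1968), 190--194.
\bibitem{ZP} V. V. Zhikov and A. L. Pyatnitskii, Homogenization of random singular structures and random measures, \emph{Izv. Math.} 70 (2006), 19--67.
\end{thebibliography}

\end{document}
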